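\documentclass[a4paper,10pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,booktabs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\q}{\mathbf{q}}
\newcommand{\del}{\partial}
\newcommand{\delbar}{\overline{\partial}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\step}[2]{\par\smallskip\noindent\texttt{Step #1} -- {\itshape #2}\par\noindent}
\DeclareMathOperator{\diag}{diag}

\title{Fundamental groups of $\del\delbar$-threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

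\begin{abstract}
We prove that every finitely presented group with finite abelianization is the fundamental group of a compact complex threefold satisfying the $\del\delbar$-Lemma. The threefold is obtained from a quotient of $\SL(2;\C)$ by replacing elliptic curves with Hopf surfaces. Its cohomology is computed by an explicit finite-dimensional sub-complex, and the $\del\delbar$-Lemma follows from the non-vanishing of a determinant. The same construction shows that degeneration of the Fr\"olicher spectral sequence at the first page puts no restriction on the fundamental group. As an application, we determine which torsion-free free products and which closed hyperbolic $3$-manifold groups are fundamental groups of $\del\delbar$-manifolds.
\end{abstract}

\maketitle

\section*{Introduction}

The double complex $\left(A^{\bullet,\bullet}(X),\del,\delbar\right)$ of forms on a compact complex manifold $X$ defines, along with the de Rham and Dolbeault cohomologies, the \emph{Bott-Chern} and \emph{Aeppli cohomologies}
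$$ H^{\bullet,\bullet}_{BC}(X):=\frac{\ker\del\cap\ker\delbar}{\operatorname{im}\del\delbar}\;,\qquad
H^{\bullet,\bullet}_{A}(X):=\frac{\ker\del\delbar}{\operatorname{im}\del+\operatorname{im}\delbar}\;. $$
One says that $X$ satisfies the \emph{$\del\delbar$-Lemma}, or is a \emph{$\del\delbar$-manifold}, if the first of these injects into the de Rham cohomology. Compact K\"ahler manifolds have this property, which accounts for their Hodge decomposition and their formality, \cite{dgms}. See \cite{stelzig} for a recent survey.

Serre's problem asks which groups are fundamental groups of projective, or of compact K\"ahler, manifolds; see \cite{abckt}. Some of the known restrictions, such as the evenness of $b_1$ and $1$-formality, follow from the $\del\delbar$-Lemma alone, and they are empty when $b_1=0$. Others are proved with the K\"ahler metric, and remain strong when $b_1=0$. For instance, a K\"ahler group cannot be a non-trivial free product, \cite{gromov}, nor the group of a closed hyperbolic $3$-manifold, \cite{carlson-toledo}, nor $\SL(3;\Z)$, \cite{simpson}. At the other extreme, C.~H. Taubes proved that every finitely presented group is the fundamental group of a compact complex threefold, \cite{taubes}; see also \cite{panov-petrunin}. This leaves Serre's problem for the intermediate class: \emph{which groups are fundamental groups of $\del\delbar$-manifolds?}

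Taubes' construction does not answer this question. His threefolds are twistor spaces, and a twistor space can satisfy the $\del\delbar$-Lemma only if the underlying $4$-manifold has $b_1=0$ and a definite intersection form, \cite{eastwood-singer}. This excludes every group having a non-zero real class of degree two and square zero. Other known $\del\delbar$-manifolds include general Clemens manifolds, \cite{friedman,li}, which are simply connected, examples by H. Kasuya and J. Stelzig, see \cite[\S2.2]{stelzig}, and certain solvmanifolds.

Our use of sub-complexes follows the study of solvmanifolds by D. Angella and H. Kasuya, \cite{angella-kasuya}. They control the Bott-Chern cohomology by a finite-dimensional sub-complex that computes the Dolbeault cohomology. Only the forms whose character is trivial on the discrete group enter this sub-complex. For the completely-solvable Nakamura manifold, a generic choice of the imaginary period of the lattice then yields the $\del\delbar$-Lemma.

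\medskip

In this note, we use sub-complexes on quotients of $\SL(2;\C)$, and we carry them through a surgery that changes the fundamental group; see Proposition \ref{prop:dolbeault} and Theorem \ref{thm:surgery}. This solves the problem for all groups with $b_1=0$.

\smallskip
\noindent{\bfseries Theorem (see Theorem \ref{thm:main}).\ }{\itshape
Every finitely presented group with finite abelianization is the fundamental group of a compact complex threefold that satisfies the $\del\delbar$-Lemma. The threefold can be chosen balanced and with trivial canonical bundle.}
\smallskip

The dimension is optimal, since $\del\delbar$-surfaces are K\"ahler. For arbitrary groups, one half of the Hodge decomposition can still be achieved.

\smallskip
\noindent{\bfseries Theorem (see Theorem \ref{thm:degeneration}).\ }{\itshape
Every finitely presented group is the fundamental group of a compact complex threefold whose Fr\"olicher spectral sequence degenerates at the first page.}
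\smallskip

When $b_1>0$, the Albanese map gives restrictions that go beyond formality. We do not solve the problem for all such groups. For the following class we reduce it to the K\"ahler case.

\smallskip
\noindent{\bfseries Theorem (see Theorem \ref{thm:dichotomy}).\ }{\itshape
Let $\Pi$ be a torsion-free finitely presented group such that $b_1(\Pi/N)\leq1$ for every non-trivial finitely generated normal subgroup $N$. Then $\Pi$ is the fundamental group of a $\del\delbar$-manifold if and only if $b_1(\Pi)=0$ or $\Pi$ is a K\"ahler group.}
\smallskip

Several ingredients have precedents. The surgery is a form of K. Kodaira's logarithmic transformation, and the replacement of an elliptic curve by a Hopf surface goes back to H. Tsuji, \cite{tsuji}. J. Fine and D. Panov built simply connected threefolds with trivial canonical bundle by resolving orbifold quotients of $\SL(2;\C)$, \cite{fine-panov}. Dividing by a finite group in order to gain the $\del\delbar$-Lemma appears in \cite{astt} and, as far as we recall, in the work of Kasuya and Stelzig; we claim no novelty for Proposition \ref{prop:base}. Our determinant condition plays the role that the non-degeneracy of a period matrix has in \cite{friedman,li}.

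\section{Sub-complexes and surgery along elliptic curves}\label{sec:surgery}

In this section, we define the surgery and compute its effect on cohomology. Compact manifolds are assumed to be connected.

\subsection{A criterion for threefolds}

By \cite[(5.21)]{dgms}, a compact complex manifold satisfies the $\del\delbar$-Lemma if and only if its Fr\"olicher spectral sequence degenerates at $E_1$ and the Hodge filtration satisfies $H^k(X;\C)=F^p\oplus\bar F^{k+1-p}$ for all $k$ and $p$. On a threefold, Serre duality allows us to work with two columns only.

\begin{lem}\label{lem:criterion}
Let $X$ be a compact complex threefold. Let $C^{\bullet,\bullet}\subseteq A^{\bullet,\bullet}(X)$ be a sub-complex consisting of $d$-closed forms and concentrated in the bi-degrees $(0,0)$, $(0,3)$, $(1,1)$, $(1,2)$. Suppose that $\left(C^{p,\bullet},\delbar\right)\hookrightarrow\left(A^{p,\bullet}(X),\delbar\right)$ is a quasi-isomorphism for $p\in\{0,1\}$. Then $X$ satisfies the $\del\delbar$-Lemma.
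\end{lem}

\begin{proof}
By Serre duality, $H^{p,q}_{\delbar}(X)=0$ unless $p=q$ or $p+q=3$. The Fr\"olicher differentials leaving the columns $p=0,1$ vanish, because all classes there have $d$-closed representatives. Those leaving the column $p=2$ land in $H^{3,1}_{\delbar}(X)=H^{3,2}_{\delbar}(X)=0$. So the spectral sequence degenerates.

For $k\neq3$, the condition on the filtration follows from the vanishing above. For $k=3$, the quotient $H^3/F^1$ is spanned by $C^{0,3}\subseteq\bar F^3$, and $H^3/F^2$ is spanned by $C^{0,3}\oplus C^{1,2}\subseteq\bar F^2$. Hence $H^3=F^1+\bar F^3=F^2+\bar F^2$. These sums are direct since $h^{3,0}=h^{0,3}$ and $h^{2,1}=h^{1,2}$.
\end{proof}

\subsection{The surgery}

\begin{assumption}\label{ass:curves}
Let $X_0$ be a compact complex threefold containing elliptic curves $E_1,\dots,E_m$ with disjoint neighbourhoods of the form
$$ U^0_a=(\C\times B)/\Lambda_a\;,\qquad \mu\cdot(w,z)=\left(w+\mu,\,\varepsilon_a(\mu)z\right)\;,\qquad E_a=\{z=0\}\;. $$
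Here $B\subset\C^2$ is a ball centred at $0$, $\Lambda_a\subset\C$ is a lattice, and $\varepsilon_a\colon\Lambda_a\to\{\pm1\}$ is a non-trivial character.
\end{assumption}

For each $a$, choose $\lambda_a\in\Lambda_a$ with $\varepsilon_a(\lambda_a)=-1$, and set $\kappa_a:=\lambda_a/(\pi i)\neq0$. We omit the index $a$ when working near one curve.

Let $\Lambda^+:=\ker\varepsilon$. Then $U^0\setminus E$ is a principal $\C/\Lambda^+$-bundle over $(B\setminus\{0\})/{\pm1}$. Let $\tilde B\to B/{\pm1}$ be the minimal resolution, and let $R\simeq\mathbb{P}^1$ be its exceptional $(-2)$-curve. The surface $\tilde B$ has the two charts
$$ (u,v)=\left(z_1^2,\,z_2/z_1\right)\;,\qquad (u',v')=\left(z_2^2,\,z_1/z_2\right)\;. $$
Since $\kappa\pi i=\lambda$ and $2\lambda\in\Lambda^+$, the expressions
$$ w_1:=w-\kappa\log z_1\;,\qquad w_2:=w-\kappa\log z_2 $$
are well-defined maps to $\C/\Lambda^+$ on the open subsets $\{z_1\neq0\}$ and $\{z_2\neq0\}$ of $U^0$. They trivialize the bundle there. The transition function $w_2-w_1=-\kappa\log v$ is holomorphic across $u=0$. So the bundle extends to a holomorphic principal bundle $f\colon U\to\tilde B$, with charts $(u,v,w_1)$ and $(u',v',w_2)$. The divisor $D:=f^{-1}(R)$ is a Hopf surface, and $U\setminus D=U^0\setminus E$.

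Replacing each $U^0_a$ by $U_a$, we get a compact complex threefold
$$ X=X(\lambda_1,\dots,\lambda_m)\;,\qquad W:=X\setminus\textstyle\bigcup_aD_a=X_0\setminus\bigcup_aE_a\;. $$

\begin{lem}\label{lem:pi1}
The group $\pi_1(X)$ is the quotient of $\pi_1(X_0)$ by the normal closure of the images of the elements $\lambda_a\in\Lambda_a=\pi_1(E_a)$. If the canonical bundle of $X_0$ is trivial, then so is that of $X$.
\end{lem}

\begin{proof}
The curves have real codimension $4$, so $\pi_1(W)=\pi_1(X_0)$. Adding the divisors $D_a$ kills their meridians. When $u$ turns once around $0$, with $v$ and $w_1$ fixed, the point $(w,z)$ moves to $(w+\lambda,-z)$. Hence the meridian represents $\lambda$.

On $U^0$, a holomorphic volume form is $h(z)\,dw\wedge dz_1\wedge dz_2$, with $h$ even and nowhere zero. It equals $\frac12h\,dw_1\wedge du\wedge dv$, and similarly in the other chart. So it extends to $U$ without zeros.
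\end{proof}

Fix a smooth, real, even function $\psi$ on $B\setminus\{0\}$ that equals $\log|z|^2$ near $0$ and vanishes near $\partial B$. Set
$$ \theta:=dw-\kappa\,\del\psi\;,\qquad \eta:=\del\delbar\psi\;,\qquad \nu:=\eta\wedge\eta\;. $$
Near $D$, we have $\theta=dw_1-\kappa\,\del\log(1+|v|^2)$ and $\eta=\del\delbar\log(1+|v|^2)$. Hence $\theta$ is smooth on $U$, and $\eta$ is the pull-back of a closed form with compact support on $\tilde B$, whose integral over $R$ is non-zero. We extend $\eta$ and $\nu$ by zero to $X$. Since $\bar\eta=-\eta$,
\begin{equation}\label{eq:structure}
\del\theta=0\;,\qquad \delbar\theta=\kappa\,\eta\;,\qquad \del(\eta\wedge\bar\theta)=-\bar\kappa\,\nu\;,\qquad \del\delbar(\theta\wedge\bar\theta)=-|\kappa|^2\,\nu\;.
\end{equation}
The form $\nu$ vanishes near $D$. It is therefore also a closed $(2,2)$-form on $X_0$, and as such \emph{it does not depend on $\lambda$}.

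Finally, fix an even cut-off function $\chi$ with compact support in $B$, equal to $1$ on a ball containing the support of $\psi$.

\subsection{The Dolbeault cohomology}

We first compare the two local models. Let $S^p_0$ and $S^p$ be the spaces of germs of holomorphic $p$-forms along $E\subset U^0$ and along $D\subset U$, respectively. By Hartogs' theorem, $S^p\subseteq S^p_0$.

\begin{lem}\label{lem:local}
We have $S^0_0=S^0$ and $S^1_0=S^1\oplus\C\,dw$. For $p\in\{0,1\}$, the $\delbar$-cohomology of the germs of $(p,\bullet)$-forms is
$$ S^p_0\oplus\left(S^p_0\wedge d\bar w\right)\ \text{ along }E\;,\qquad S^p\oplus\left(S^p\wedge\bar\theta\right)\ \text{ along }D\;. $$
\end{lem}

\begin{proof}
Holomorphic forms near $E$ have coefficients independent of $w$. So $S^0_0$ consists of the even germs $h(z)$, and $S^1_0$ consists of the forms $h\,dw+\alpha$, where $\alpha$ is a $1$-form in $z$ invariant under $z\mapsto-z$. Both $h$ and $\alpha$ are holomorphic on $\tilde B$, as one checks on the generators $z_jz_k$ and $z_j\,dz_k$. Since $dw=dw_1+\frac\kappa2\frac{du}{u}$, the form $h\,dw$ is holomorphic along $D$ if and only if $h(0)=0$. This gives the first assertion.

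The cohomology along $E$ is obtained from the K\"unneth formula on the double cover $(\C/\Lambda^+)\times B$, by taking invariants.

Consider now $D$. The successive quotients of $\Oh_{\tilde B}$ and $\Omega^1_{\tilde B}$ by powers of the ideal of $R$ are $\Oh_R(2n)$ and $\Oh_R(2n-2)\oplus\Oh_R(2n+2)$, for $n\geq0$. The space $B/{\pm1}$ is Stein. So the theorem on formal functions gives
$$ H^1(\tilde B;\Oh)=0\;,\qquad H^1(\tilde B;\Omega^1)=\C\,[\eta]\;, $$
and coherent sheaves on $\tilde B$ have no $H^2$. We have $\Omega^1_U=f^*\mathcal{E}$, where the sheaf $\mathcal{E}$ of invariant $1$-forms is an extension
$$ 0\to\Omega^1_{\tilde B}\to\mathcal{E}\to\Oh_{\tilde B}\to0\;. $$
The connecting map sends $1$ to $[\delbar\theta]=\kappa[\eta]$, whence $H^1(\tilde B;\mathcal{E})=0$. The $\delbar$-closed form $\bar\theta$ trivializes $R^1f_*\Oh_U$. By the projection formula and the Leray spectral sequence,
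$$ H^\bullet(U;\Omega^p)=H^0(U;\Omega^p)\oplus\left(H^0(U;\Omega^p)\wedge\bar\theta\right)\qquad\text{for }p\in\{0,1\}\;. $$
The same holds over every smaller ball, and we pass to the limit.
\end{proof}

\begin{prop}\label{prop:dolbeault}
Let $X_0$ be as in Assumption \ref{ass:curves}, and let $X=X(\lambda_1,\dots,\lambda_m)$.
\begin{enumerate}
\item We have $h^{0,q}(X)=h^{0,q}(X_0)$ for every $q$. If $\delbar$-closed forms with compact support in $W$ give a basis of $H^{0,q}_{\delbar}(X_0)$, then they give a basis of $H^{0,q}_{\delbar}(X)$.
\item If $H^{1,\bullet}_{\delbar}(X_0)=0$, then the $2m$ forms $\eta_a$ and $\eta_a\wedge\bar\theta_a$ give a basis of $H^{1,\bullet}_{\delbar}(X)$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $p\in\{0,1\}$. The forms with compact support in $W$ are a sub-complex of both $A^{p,\bullet}(X_0)$ and $A^{p,\bullet}(X)$. The quotients are the complexes of germs along $\bigcup E_a$ and along $\bigcup D_a$. Denoting their cohomologies by $\mathcal{H}^\bullet_0$ and $\mathcal{H}^\bullet$, we get exact sequences
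\begin{gather*}
\mathcal{H}^{q-1}_0\xrightarrow{\delta_0}H^{p,q}_c(W)\to H^{p,q}_{\delbar}(X_0)\to\mathcal{H}^q_0\xrightarrow{\delta_0}H^{p,q+1}_c(W)\;,\\
\mathcal{H}^{q-1}\xrightarrow{\ \delta\ }H^{p,q}_c(W)\to H^{p,q}_{\delbar}(X)\to\mathcal{H}^q\xrightarrow{\ \delta\ }H^{p,q+1}_c(W)\;.
\end{gather*}
By Lemma \ref{lem:local}, the rule $s+s'\wedge\bar\theta\mapsto s+s'\wedge d\bar w$ defines an injection $\iota\colon\mathcal{H}^\bullet\to\mathcal{H}^\bullet_0$.

We claim that $\delta=\delta_0\circ\iota$. Take a cut-off function $\chi'$, equal to $1$ near $z=0$ and supported where $s$ and $s'$ are defined. The germ of $\theta$ along $D$ does not depend on the choice of $\psi$. So, to compute $\delta$, we may take $\psi$ supported where $\chi'=1$. Both connecting maps then give the class of $\delbar\chi'\wedge(s+s'\wedge d\bar w)$.

For $p=0$, the map $\iota$ is an isomorphism. Hence $\delta$ and $\delta_0$ have the same image and isomorphic kernels, and (1) follows.

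For $p=1$, the hypothesis says that $\delta_0$ is an isomorphism. Hence $\delta$ is injective, and $H^{1,\bullet}_{\delbar}(X)$ is its cokernel. By Lemma \ref{lem:local}, a basis is given by the forms $\delbar\chi\wedge dw$ and $\delbar\chi\wedge dw\wedge d\bar w$, one pair for each curve. By \eqref{eq:structure}, on $X$ we have
$$ \delbar(\chi\,\theta)=\delbar\chi\wedge dw+\kappa\,\eta\;,\qquad
\delbar(\chi\,\theta\wedge\bar\theta)=\delbar\chi\wedge dw\wedge d\bar w+\kappa\,\eta\wedge\bar\theta\;. $$
Since $\kappa\neq0$, this proves (2).
\end{proof}

\subsection{The Bott-Chern cohomology}

By \eqref{eq:structure}, the forms $\eta_a\wedge\bar\theta_a$ are not $d$-closed. The obstruction to correcting them is the Bott-Chern class of $\nu_a$ on $X$. We show that it vanishes for a generic choice of the $\lambda_a$.

\begin{thm}\label{thm:surgery}
Let $X_0$ be as in Assumption \ref{ass:curves}. Suppose that $X_0$ satisfies the $\del\delbar$-Lemma and that $H^{1,\bullet}_{\delbar}(X_0)=0$. Then there is a polynomial $P\in\C[t_1,\dots,t_m]$ with $P(0)=1$ such that $X(\lambda_1,\dots,\lambda_m)$ satisfies the $\del\delbar$-Lemma whenever
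$$ P\left(|\kappa_1|^2,\dots,|\kappa_m|^2\right)\neq0\;. $$
\end{thm}

\begin{proof}
By Serre duality, $H^{2,2}_{\delbar}(X_0)=0$. By the $\del\delbar$-Lemma, there are smooth $(1,1)$-forms $\tau_a$ on $X_0$ with $\nu_a=\del\delbar\tau_a$. Set
$$ V_b:=\int_{E_b}dw\wedge d\bar w\neq0\;,\qquad g_{ab}:=\frac1{V_b}\int_{E_b}\tau_a\;,\qquad
P(t):=\det\bigl(\mathrm{id}-(g_{ab}\,t_b)_{a,b}\bigr)\;. $$
None of these depends on the $\lambda_a$. Suppose that $P(|\kappa_1|^2,\dots,|\kappa_m|^2)\neq0$, and let $\beta$ be any smooth $(1,1)$-form on $X$ with $\del\delbar\beta=0$.

\step{1}{There are constants $c_b$ such that, for every smooth $(1,1)$-form $\varphi$ on $X_0$,}
\begin{equation}\label{eq:residue}
\int_W\beta\wedge\del\delbar\varphi=\sum_bc_b\int_{E_b}\varphi\;.
\end{equation}
On the region $|z_2|\leq|z_1|$, we have
$$ du=2z_1\,dz_1\;,\qquad dv=\frac{dz_2-v\,dz_1}{z_1}\;,\qquad dw_1=dw-\kappa\,\frac{dz_1}{z_1}\;, $$
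and the region $|z_1|\leq|z_2|$ is symmetric. Hence a smooth $k$-form on $X$ has size $O(|z|^{-k})$ with respect to a smooth metric on $X_0$. In particular $\beta$ is integrable on $X_0$, and the left-hand side of \eqref{eq:residue} defines a $d$-closed current $\Sigma$ of bi-dimension $(1,1)$ on $X_0$.

On $W$, we have $\beta\wedge\del\delbar\varphi=d\left(\beta\wedge\delbar\varphi+\del\beta\wedge\varphi\right)$. Apply Stokes' theorem outside the tubes $\{|z|<r\}$. Their boundaries have volume $O(r^3)$, and there $\beta=O(r^{-2})$ and $\del\beta=O(r^{-3})$. Letting $r\to0$, we get
$$ |\Sigma(\varphi)|\leq\mathrm{const}\cdot\sup\nolimits_{\,\bigcup E_b}|\varphi|\;. $$
So $\Sigma$ is closed, has order zero, and is supported on $\bigcup E_b$. By the support theorem, \cite[III.2.14]{demailly}, such a current is a linear combination of the currents of integration on the $E_b$.

\step{2}{The numbers $x_a:=\int_X\beta\wedge\nu_a$ vanish.}
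Take $\varphi=\chi\,dw\wedge d\bar w$ near $E_b$. By \eqref{eq:structure}, on $X$ we have
$$ \del\delbar(\chi\,\theta_b\wedge\bar\theta_b)=\del\delbar\varphi-|\kappa_b|^2\,\nu_b\;. $$
The left-hand side pairs to zero with $\beta$. Hence \eqref{eq:residue} gives $c_bV_b=|\kappa_b|^2x_b$. Now take $\varphi=\tau_a$ in \eqref{eq:residue}:
$$ x_a=\sum_bc_b\,V_b\,g_{ab}=\sum_bg_{ab}\,|\kappa_b|^2\,x_b\;. $$
The determinant of this linear system is non-zero, so $x_a=0$ for every $a$.

\step{3}{The threefold $X$ satisfies the $\del\delbar$-Lemma.}
The pairing $H^{2,2}_{BC}(X)\times H^{1,1}_A(X)\to\C$ is perfect, \cite[\S2]{schweitzer}. By Step 2, there are therefore smooth forms $\tau'_a$ on $X$ with $\nu_a=\del\delbar\tau'_a$. By \eqref{eq:structure}, the $(1,2)$-form
$$ \xi_a:=\eta_a\wedge\bar\theta_a+\bar\kappa_a\,\delbar\tau'_a $$
is $d$-closed, and it has the same Dolbeault class as $\eta_a\wedge\bar\theta_a$.

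On $X_0$, Hodge symmetry and Serre duality give $h^{0,1}=h^{1,0}=0$ and $h^{0,2}=h^{2,0}=h^{1,3}=0$. So $h^{0,1}(X)=h^{0,2}(X)=0$ by Proposition \ref{prop:dolbeault}(1). By Serre duality, $H^{0,3}_{\delbar}(X)$ is identified with the space of conjugates of holomorphic $3$-forms, and these are $d$-closed. Together with Proposition \ref{prop:dolbeault}(2), this shows that
$$ C^{\bullet,\bullet}:=\C\oplus\overline{H^0(X;\Omega^3)}\oplus\C\left\langle\eta_a,\;\xi_a\;\middle\vert\;1\leq a\leq m\right\rangle $$
satisfies the hypotheses of Lemma \ref{lem:criterion}.
\end{proof}

\section{Applications}

We now construct threefolds $X_0$ whose elliptic curves carry the relations of a given group.

\subsection{Hyperbolic $3$-manifolds}

We use two results from $3$-dimensional topology.
\begin{itemize}
\item Every non-empty link in a closed oriented $3$-manifold is homotopic to a link whose complement has a complete hyperbolic metric of finite volume. This is \cite[Theorem 1.1]{myers}, combined with W. Thurston's hyperbolization of Haken manifolds, \cite{thurston}.
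\item After excluding finitely many slopes on each cusp of such a complement, every Dehn filling is hyperbolic, and the cores of the filling tori are disjoint simple closed geodesics, \cite[\S5.8]{thurston-notes}.
\end{itemize}

\begin{lem}\label{lem:three-manifold}
Let $\Pi$ be a group with a finite presentation having $s\geq1$ relators. There exist a closed oriented hyperbolic $3$-manifold $M$ and disjoint simple closed geodesics $c_1,\dots,c_s$ in $M$ such that
$$ \pi_1(M)/\langle\!\langle c_1,\dots,c_s\rangle\!\rangle\simeq\Pi\qquad\text{and}\qquad[c_a]=0\ \text{ in }H_1(M;\Q)\;. $$
In particular, $b_1(M)=b_1(\Pi)$.
\end{lem}

\begin{proof}
Take a connected sum of copies of $S^1\times S^2$, one for each generator. Represent the relators by a link with hyperbolic complement. Let $Y$ be its exterior, with boundary tori $T_1,\dots,T_s$. Killing the subgroups $\pi_1(T_a)$ in $\pi_1(Y)$ gives $\Pi$. In any Dehn filling, the image of $\pi_1(T_a)$ is generated by the core $c_a$. So the first condition holds for all slopes $\sigma_a\in H_1(T_a;\Z)$.

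The kernel $L$ of $\bigoplus_aH_1(T_a;\Q)\to H_1(Y;\Q)$ is Lagrangian, by Poincar\'e duality. If the $\sigma_a$ span a complement of $L$, then all of $H_1(\partial Y;\Q)$ dies in the filling, and the second condition holds. Spanning a complement is the non-vanishing of a multilinear form in $(\sigma_1,\dots,\sigma_s)$. This form is not zero, because every Lagrangian is transverse to a coordinate Lagrangian, \cite[\S41]{arnold}. The non-excluded slopes span each $H_1(T_a;\Q)$. Hence the form is non-zero on some choice of non-excluded slopes.
\end{proof}

\subsection{Quotients of $\SL(2;\C)$}

Let $G:=\SL(2;\C)$, with Lie algebra $\g$, and let $\mathbb{H}^3=G/\SU(2)$, with base point $o$. The holonomy of a closed oriented hyperbolic $3$-manifold $M$ lifts to $G$, \cite{culler}. So $M=\Gamma\backslash\mathbb{H}^3$ for a torsion-free lattice $\Gamma\subset G$. Let $Q=\{\pm1,\pm\mathbf{i},\pm\mathbf{j},\pm\mathbf{k}\}\subset\SU(2)$ be the quaternion group, and set
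$$ X_0:=\Gamma\backslash G/Q\;. $$
Since $\Gamma$ is torsion-free, $\Gamma\times Q$ acts freely on $G$. Hence $X_0$ is a compact complex threefold with $\pi_1(X_0)=\Gamma\times Q$, and it is a smooth fibre bundle over $M$. The bi-invariant holomorphic volume form of $G$ trivializes its canonical bundle.

D. Akhiezer proved that pulling back and taking $(0,q)$-components gives an isomorphism
\begin{equation}\label{eq:akhiezer}
H^q(M;\C)\stackrel{\simeq}{\to}H^{0,q}_{\delbar}(\Gamma\backslash G)\;,
\end{equation}
see \cite{akhiezer}. (As $G$ is Stein, the right-hand side is $H^q(\Gamma;\Oh(G))$. Its isotypic components under right translations are $H^q(\Gamma;V^*)\otimes V$, for the irreducible holomorphic representations $V$. These vanish for non-trivial $V$ by \cite[VII.6.7]{borel-wallach}.)

\begin{prop}\label{prop:base}
We have $H^{0,\bullet}_{\delbar}(X_0)\simeq H^\bullet(M;\C)$ and $H^{1,\bullet}_{\delbar}(X_0)=0$. If $b_1(M)=0$, then $X_0$ satisfies the $\del\delbar$-Lemma.
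\end{prop}

\begin{proof}
The left-invariant holomorphic forms trivialize $\Omega^p$ on $\Gamma\backslash G$. By \eqref{eq:akhiezer},
$$ H^{p,q}_{\delbar}(X_0)\simeq\left(\wedge^p\g^*\right)^Q\otimes H^q(M;\C)\;. $$
The $Q$-module $\g^*$ is the sum of the three non-trivial characters of $Q$, so it has no invariants. If $b_1(M)=0$, then also $b_2(M)=0$. In this case Lemma \ref{lem:criterion} applies to the span of $1$ and the conjugate of the holomorphic volume form.
\end{proof}

For $\q\in\{\mathbf{i},\mathbf{j},\mathbf{k}\}$, let $T_\q\simeq\C^*$ be the centralizer of $\q$ in $G$. The orbits $L_\q:=T_\q\cdot o$ are three distinct geodesics through $o$, each preserved by $Q$. For a simple closed geodesic $c\subset M$, set
$$ E(c,\q):=\left\{\Gamma gQ\in X_0\;:\;g\cdot L_\q\text{ is a lift of }c\right\}\;. $$

\begin{lem}\label{lem:curves}
Let $c_1,\dots,c_s$ be disjoint simple closed geodesics in $M$, represented by $\gamma_1,\dots,\gamma_s\in\Gamma$. The sets $E(c_a,\q)$ are disjoint elliptic curves as in Assumption \ref{ass:curves}, with
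$$ \Lambda=\Z\,\ell_a\oplus\Z\,\tfrac{\pi i}2\;,\qquad\varepsilon(\ell_a)=1\;,\qquad\varepsilon\left(\tfrac{\pi i}2\right)=-1\;, $$
where $e^{\pm\ell_a}$ are the eigenvalues of $\gamma_a$. Up to conjugacy, the map $\Lambda\to\Gamma\times Q$ sends $\ell_a$ to $(\gamma_a,1)$ and $\frac{\pi i}2$ to $(1,\q^{-1})$.
\end{lem}

\begin{proof}
If $\Gamma gQ$ lies on $E(c_a,\q)$ and on $E(c_b,\q')$, then the lifts $gL_\q$ and $gL_{\q'}$ meet at $g\cdot o$. Since the geodesics are simple and disjoint, these lifts coincide. So $a=b$ and $\q=\q'$.

Fix one pair $(c,\q)$. After conjugating $\Gamma$ in $G$ and $Q$ in $\SU(2)$, we may assume that $\q=\diag(i,-i)$ and $\gamma=\diag(e^\ell,e^{-\ell})$, where $\operatorname{Re}\ell\neq0$. Write $T:=T_\q$. The stabilizer of $L_\q$ is the normalizer $TQ$ of $T$, so $E(c,\q)$ is the image of $T$.

Suppose that $\gamma'T\q'$ meets $T$, for some $\gamma'\in\Gamma$ and $\q'\in Q$. Then $\gamma'\in T\q'^{-1}$. The elements of $TQ\setminus T$ have order $4$, and $\Gamma$ is torsion-free. Hence $\q'\in Q\cap T=\langle\q\rangle$ and $\gamma'\in\Gamma\cap T=\langle\gamma\rangle$. So the image of $T$ is an embedded elliptic curve. It has a neighbourhood that is the quotient of a neighbourhood of $T$ by $\langle\gamma\rangle\times\langle\q\rangle$.

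Near $T$, use the coordinates
$$ (\C/2\pi i\Z)\times B\ni(w,z)\mapsto\begin{pmatrix}e^w&0\\0&e^{-w}\end{pmatrix}\exp\begin{pmatrix}0&z_1\\z_2&0\end{pmatrix}\;. $$
Left multiplication by $\gamma$ is $(w,z)\mapsto(w+\ell,z)$. Right multiplication by $\q$, which is the action of $(1,\q^{-1})$, is $(w,z)\mapsto\left(w+\frac{\pi i}2,-z\right)$.
\end{proof}

\subsection{Threefolds with prescribed fundamental group}

Let $\Pi$ be a finitely presented group. Take $M$ and $c_1,\dots,c_s$ from Lemma \ref{lem:three-manifold}, and let $X_0=\Gamma\backslash G/Q$. We perform the surgery along the following $m=s+2$ curves:
\begin{equation}\label{eq:choice}
\begin{array}{lll}
E_a:=E(c_a,\mathbf{i})\;, & \lambda_a:=\ell_a+\frac{\pi i}2+2\pi i\,n_a & (1\leq a\leq s)\;,\\[3pt]
E_{s+1}:=E(c_1,\mathbf{j})\;, & \lambda_{s+1}:=\frac{\pi i}2+2\pi i\,n_{s+1}\;, & \\[3pt]
E_{s+2}:=E(c_1,\mathbf{k})\;, & \lambda_{s+2}:=\frac{\pi i}2+2\pi i\,n_{s+2}\;. &
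\end{array}
\end{equation}
Here $n=(n_1,\dots,n_m)\in\Z^m$ is arbitrary. Denote the resulting threefold by $X(n)$.

\begin{thm}\label{thm:degeneration}
For every finitely presented group $\Pi$ and every $n\in\Z^m$, the threefold $X=X(n)$ has fundamental group $\Pi$, and its Fr\"olicher spectral sequence degenerates at the first page.
\end{thm}

\begin{proof}
By Lemmas \ref{lem:pi1} and \ref{lem:curves}, the group $\pi_1(X)$ is obtained from $\Gamma\times Q$ by killing $(1,\mathbf{j}^{-1})$, $(1,\mathbf{k}^{-1})$, and the elements $(\gamma_a,\mathbf{i}^{-1})$. The first two generate $Q$. So $\pi_1(X)=\Gamma/\langle\!\langle\gamma_1,\dots,\gamma_s\rangle\!\rangle\simeq\Pi$.

For $q\geq1$, every class in $H^q(M;\C)$ restricts to zero on $\bigcup c_a$; for $q=1$, this uses that the $c_a$ are rationally null-homologous. So the class has a representative vanishing near $\bigcup c_a$, and its pull-back has compact support in $W$. By Propositions \ref{prop:base} and \ref{prop:dolbeault}(1), every class in $H^{0,\bullet}_{\delbar}(X)$ is then represented by the $(0,\bullet)$-component of a $d$-closed form. Hence all differentials leaving the column $p=0$ vanish.

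It also follows, by Stokes' theorem and Serre duality, that a $d$-exact $(3,q)$-form is $\delbar$-exact. Hence all differentials entering the column $p=3$ vanish.

The only remaining differential is $d_1\colon H^{1,\bullet}_{\delbar}(X)\to H^{2,\bullet}_{\delbar}(X)$. We use the basis of Proposition \ref{prop:dolbeault}(2). The forms $\eta_a$ are closed, and $d_1[\eta_a\wedge\bar\theta_a]=-\bar\kappa_a[\nu_a]$. We have $\nu_a\wedge\eta_b=0$ for all $b$: the supports are disjoint for $b\neq a$, and $\eta_a$ is pulled back from a surface. By Serre duality, $[\nu_a]=0$ in $H^{2,2}_{\delbar}(X)$.
\end{proof}

The integers $n_a$ do not affect the fundamental group, so we are free to use them to get the $\del\delbar$-Lemma.

\begin{thm}\label{thm:main}
Let $\Pi$ be a finitely presented group with finite abelianization. For a suitable $n\in\Z^m$, the compact complex threefold $X=X(n)$ has fundamental group $\Pi$, satisfies the $\del\delbar$-Lemma, has trivial canonical bundle, and admits a balanced metric.
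\end{thm}

\begin{proof}
The fundamental group and the canonical bundle are given by Theorem \ref{thm:degeneration} and Lemma \ref{lem:pi1}.

\step{1}{The $\del\delbar$-Lemma.}
We have $b_1(M)=b_1(\Pi)=0$. By Proposition \ref{prop:base}, Theorem \ref{thm:surgery} applies and gives a non-zero polynomial $P$. By \eqref{eq:choice}, each $|\kappa_a|^2$ takes infinitely many values as $n_a$ runs over $\Z$. A non-zero polynomial cannot vanish on a product of infinite sets. So $P(|\kappa_1|^2,\dots,|\kappa_m|^2)\neq0$ for some $n$, which we fix.

\step{2}{The balanced metric.}
Let $T$ be a positive current of bi-degree $(1,1)$ on $X$ that is the $(1,1)$-component of an exact current. By M.~L. Michelsohn's criterion, \cite[Theorem 4.7]{michelsohn}, it suffices to show that $T=0$. Note that $\del\delbar T=0$, and that $T$ vanishes on closed $(2,2)$-forms.

We use two theorems of L. Alessandrini and G. Bassanelli on positive $\del\delbar$-closed currents of bi-dimension $(p,p)$.
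\begin{itemize}
\item If such a current is defined outside an analytic set of dimension less than $p$, then its trivial extension $\tilde T$ exists and satisfies $i\del\delbar\tilde T\leq0$, \cite{ab-extension}; see also \cite{dee}.
\item If such a current is supported on a compact analytic set of pure dimension $p$, then it is a linear combination of the components of that set, \cite{ab-support}.
\end{itemize}

Let $\varphi_1,\varphi_2,\varphi_3$ be a basis of $\g^*$ made of eigenvectors for $Q$. The Hermitian form $\omega:=i\sum_k\varphi_k\wedge\bar\varphi_k$ descends to $X_0$. The $d\varphi_k$ span $\wedge^2\g^*$, so $i\del\delbar\omega=\sum_kd\varphi_k\wedge d\bar\varphi_k$ is strictly positive. Let $\tilde T$ be the trivial extension of $T\vert_W$ to $X_0$. Then
$$ 0\leq\int_{X_0}\tilde T\wedge i\del\delbar\omega=\int_{X_0}i\del\delbar\tilde T\wedge\omega\leq0\;, $$
so $\tilde T=0$. Therefore $T=\sum_at_a[D_a]$ for some constants $t_a$.

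By Step 1, $H^4(X;\C)$ is spanned by closed $(2,2)$-forms, so the de Rham class of $T$ is zero. By the Poincar\'e--Lelong formula applied to $\psi$, the class of $D_a$ is a non-zero multiple of that of $\eta_a$. These classes are independent by Proposition \ref{prop:dolbeault}(2) and Step 1. Hence $T=0$.
\end{proof}

\begin{rem}
Taking products with projective spaces gives $\del\delbar$-manifolds with fundamental group $\Pi$ in every complex dimension at least $3$. Note also that $X$ contains the non-K\"ahler surfaces $D_a$. That a $\del\delbar$-threefold can contain a non-K\"ahler surface was shown by W. Liu and S. Rao, \cite{liu-rao}.
\end{rem}

\subsection{Groups with positive first Betti number}

The necessity part of the next result is the usual argument with the Albanese map; compare \cite{campana,abckt}.

\begin{thm}\label{thm:dichotomy}
Let $\Pi$ be a torsion-free finitely presented group such that $b_1(\Pi/N)\leq1$ for every non-trivial finitely generated normal subgroup $N$. Then $\Pi$ is the fundamental group of a $\del\delbar$-manifold if and only if $b_1(\Pi)=0$ or $\Pi$ is the fundamental group of a compact K\"ahler manifold.
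\end{thm}

\begin{proof}
Sufficiency follows from Theorem \ref{thm:main}. Conversely, let $X$ be a $\del\delbar$-manifold with $\pi_1(X)=\Pi$ and $b_1(\Pi)>0$. By the Hodge decomposition of $H^1(X;\C)$, we have $b_1(\Pi)\geq2$, and the Albanese map $X\to A$ is an isomorphism on $H_1(\,\cdot\,;\Q)$.

The Stein factorization of this map is finite over the torus $A$, so it has a K\"ahler resolution $Y$. Replace $X$ by a smooth modification, which does not change $\pi_1$. We get a surjective holomorphic map $h\colon X\to Y$ with connected fibres. Let $Y^\circ\subseteq Y$ be the set of its regular values, let $X^\circ:=h^{-1}(Y^\circ)$, and let $F$ be a smooth fibre. The sequence
$$ \pi_1(F)\to\pi_1(X^\circ)\to\pi_1(Y^\circ)\to1 $$
is exact, and $\pi_1(X^\circ)\to\Pi$ is surjective. So the image $N$ of $\pi_1(F)$ in $\Pi$ is normal and finitely generated. Since $F$ maps to a point of $A$, we have $b_1(\Pi/N)=b_1(\Pi)\geq2$. Hence $N$ is trivial, and we get a surjection $\rho\colon\pi_1(Y^\circ)\to\Pi$.

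The kernel of $\pi_1(Y^\circ)\to\pi_1(Y)$ is normally generated by the meridians of the divisors contained in $Y\setminus Y^\circ$. Each of these divisors is dominated by a divisor of $X$, whose meridian maps to a positive power of the given meridian. So $\rho$ sends the meridians to torsion elements, which are trivial. Thus $\rho$ induces a surjection $\pi_1(Y)\to\Pi$. Its composition with $h_*$ is the identity of $\pi_1(Y)$, so it is an isomorphism.
\end{proof}

\section{Examples}

\begin{ex}[The cohomologies of the threefolds]
Let $\Pi$ have finite abelianization and a presentation with $s\geq1$ relators, and set $m=s+2$. Table \ref{table:numbers} collects the dimensions given by Propositions \ref{prop:dolbeault} and \ref{prop:base} and Theorem \ref{thm:main}. For the trivial group, one may take for $M$ any sufficiently long surgery on the figure-eight knot. This gives a simply connected $\del\delbar$-threefold with $b_2=3$ and $b_3=8$.

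\begin{table}[ht]
\centering
\begin{tabular}{c||c|cc||c|cc}
\toprule
 & \multicolumn{3}{c||}{$X_0$} & \multicolumn{3}{c}{$X$}\\
 & $dR$ & $\delbar$ & $BC$ & $dR$ & $\delbar$ & $BC$\\
\midrule
$(0,0)$ & $1$ & $1$ & $1$ & $1$ & $1$ & $1$\\
\midrule
$(1,1)$ & $0$ & $0$ & $0$ & $m$ & $m$ & $m$\\
\midrule
$(3,0)$, $(0,3)$ & $2$ & $1$ & $1$ & $2m+2$ & $1$ & $1$\\
$(2,1)$, $(1,2)$ & & $0$ & $0$ & & $m$ & $m$\\
\midrule
$(2,2)$ & $0$ & $0$ & $0$ & $m$ & $m$ & $m$\\
\midrule
$(3,3)$ & $1$ & $1$ & $1$ & $1$ & $1$ & $1$\\
\bottomrule
\end{tabular}
\smallskip
\caption{Betti, Hodge, and Bott-Chern numbers before and after the surgery. Those not listed are zero.}
\label{table:numbers}
\end{table}
\end{ex}

\begin{ex}[Groups with finite abelianization]
Theorem \ref{thm:main} applies to $\SL(3;\Z)$ and to $\mathrm{PSL}(2;\Z)=\Z/2*\Z/3$, which are not K\"ahler groups, and to every infinite finitely presented simple group. Every finitely presented group embeds in a finitely presented acyclic group, \cite{bdm}. Hence it embeds in the fundamental group of a $\del\delbar$-threefold, and such fundamental groups can have unsolvable word problem. In contrast, a compact K\"ahler manifold with trivial canonical bundle has a virtually abelian fundamental group.
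\end{ex}

\begin{ex}[Free products]
Let $\Pi$ be a torsion-free finitely presented group that is a non-trivial free product. Its non-trivial finitely generated normal subgroups have finite index, \cite{baumslag}, and it is not a K\"ahler group, \cite{gromov}. By Theorem \ref{thm:dichotomy}, $\Pi$ is the fundamental group of a $\del\delbar$-manifold if and only if $b_1(\Pi)=0$.

For instance, let $H$ be Higman's torsion-free acyclic group. Then $H*H$ occurs. The group $\Z^2*H$ does not, although it has the cohomology ring and the Malcev completion of $\Z^2$. So the hypothesis of Theorem \ref{thm:main} cannot be weakened to the evenness of $b_1$ together with $1$-formality.
\end{ex}

\begin{ex}[Hyperbolic $3$-manifold groups]
Let $\Pi$ be the fundamental group of a closed oriented hyperbolic $3$-manifold. Its quotient by a non-trivial finitely generated normal subgroup is virtually cyclic, \cite[Theorem 11.1]{hempel}, and it is not a K\"ahler group, \cite{carlson-toledo}. By Theorem \ref{thm:dichotomy}, $\Pi$ is the fundamental group of a $\del\delbar$-manifold if and only if the $3$-manifold is a rational homology sphere.
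\end{ex}

\begin{thebibliography}{99}

\bibitem{akhiezer} D. Akhiezer, Group actions on the Dolbeault cohomology of homogeneous manifolds, \emph{Math. Z.} \textbf{226} (1997).

\bibitem{ab-support} L. Alessandrini, G. Bassanelli, Positive $\del\delbar$-closed currents and non-K\"ahler geometry, \emph{J. Geom. Anal.} \textbf{2} (1992).

\bibitem{ab-extension} L. Alessandrini, G. Bassanelli, Plurisubharmonic currents and their extension across analytic subsets, \emph{Forum Math.} \textbf{5} (1993).

\bibitem{abckt} J. Amor\'os, M. Burger, K. Corlette, D. Kotschick, D. Toledo, \emph{Fundamental groups of compact K\"ahler manifolds}, Amer. Math. Soc., 1996.

\bibitem{angella-kasuya} D. Angella, H. Kasuya, Bott-Chern cohomology of solvmanifolds, \emph{Ann. Global Anal. Geom.} \textbf{52} (2017).

\bibitem{astt} D. Angella, T. Suwa, N. Tardini, A. Tomassini, Note on Dolbeault cohomology and Hodge structures up to bimeromorphisms, \emph{Complex Manifolds} \textbf{7} (2020).

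\bibitem{arnold} V.~I. Arnold, \emph{Mathematical methods of classical mechanics}, 2nd ed., Springer, 1989.

\bibitem{baumslag} B. Baumslag, Intersections of finitely generated subgroups in free products, \emph{J. London Math. Soc.} \textbf{41} (1966).

\bibitem{bdm} G. Baumslag, E. Dyer, C.~F. Miller III, On the integral homology of finitely presented groups, \emph{Topology} \textbf{22} (1983).

\bibitem{borel-wallach} A. Borel, N. Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., Amer. Math. Soc., 2000.

\bibitem{campana} F. Campana, Remarques sur les groupes de K\"ahler nilpotents, \emph{Ann. Sci. \'Ecole Norm. Sup.} \textbf{28} (1995).

\bibitem{carlson-toledo} J.~A. Carlson, D. Toledo, Harmonic mappings of K\"ahler manifolds to locally symmetric spaces, \emph{Publ. Math. IH\'ES} \textbf{69} (1989).

\bibitem{culler} M. Culler, Lifting representations to covering groups, \emph{Adv. Math.} \textbf{59} (1986).

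\bibitem{dee} K. Dabbek, F. Elkhadhra, H. El Mir, Extension of plurisubharmonic currents, \emph{Math. Z.} \textbf{245} (2003).

\bibitem{dgms} P. Deligne, Ph. Griffiths, J. Morgan, D. Sullivan, Real homotopy theory of K\"ahler manifolds, \emph{Invent. Math.} \textbf{29} (1975).

\bibitem{demailly} J.-P. Demailly, \emph{Complex analytic and differential geometry}, online book, 2012.

\bibitem{eastwood-singer} M. Eastwood, M. Singer, The Fr\"ohlicher spectral sequence on a twistor space, \emph{J. Differential Geom.} \textbf{38} (1993).

\bibitem{fine-panov} J. Fine, D. Panov, Hyperbolic geometry and non-K\"ahler manifolds with trivial canonical bundle, \emph{Geom. Topol.} \textbf{14} (2010).

\bibitem{friedman} R. Friedman, The $\del\delbar$-lemma for general Clemens manifolds, \emph{Pure Appl. Math. Q.} \textbf{15} (2019).

\bibitem{gromov} M. Gromov, Sur le groupe fondamental d'une vari\'et\'e k\"ahl\'erienne, \emph{C. R. Acad. Sci. Paris} \textbf{308} (1989).

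\bibitem{hempel} J. Hempel, \emph{$3$-manifolds}, Princeton Univ. Press, 1976.

\bibitem{li} C. Li, Polarized Hodge structures for Clemens manifolds, \emph{Math. Ann.} \textbf{389} (2024).

\bibitem{liu-rao} W. Liu, S. Rao, Bimeromorphic invariance of $\del\delbar$-property and blow-up formulae I: counterexamples and derived category approach, arXiv:2609.23469.

\bibitem{michelsohn} M.~L. Michelsohn, On the existence of special metrics in complex geometry, \emph{Acta Math.} \textbf{149} (1982).

\bibitem{myers} R. Myers, Excellent $1$-manifolds in compact $3$-manifolds, \emph{Topology Appl.} \textbf{49} (1993).

\bibitem{panov-petrunin} D. Panov, A. Petrunin, Telescopic actions, \emph{Geom. Funct. Anal.} \textbf{22} (2012).

\bibitem{schweitzer} M. Schweitzer, Autour de la cohomologie de Bott-Chern, arXiv:0709.3528.

\bibitem{simpson} C. Simpson, Higgs bundles and local systems, \emph{Publ. Math. IH\'ES} \textbf{75} (1992).

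\bibitem{stelzig} J. Stelzig, Differential forms and invariants of complex manifolds, \emph{Complex Manifolds} (2025), arXiv:2503.05983.

\bibitem{taubes} C.~H. Taubes, The existence of anti-self-dual conformal structures, \emph{J. Differential Geom.} \textbf{36} (1992).

\bibitem{thurston-notes} W.~P. Thurston, \emph{The geometry and topology of three-manifolds}, Princeton lecture notes, 1979.

\bibitem{thurston} W.~P. Thurston, Three-dimensional manifolds, Kleinian groups and hyperbolic geometry, \emph{Bull. Amer. Math. Soc.} \textbf{6} (1982).

\bibitem{tsuji} H. Tsuji, Complex structures on $S^3\times S^3$, \emph{T\^ohoku Math. J.} \textbf{36} (1984).

\end{thebibliography}

\end{document}
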